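\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\kS}{\mathfrak{S}}
\newcommand{\kA}{\mathfrak{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\reg}{\mathrm{reg}}

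\title[A dynamical characterization of natural automorphisms]{A dynamical characterization of natural automorphisms of irreducible symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the loxodromic birational transformations of projective irreducible holomorphic symplectic manifolds that become imprimitive on a generically finite cover. In dimension at least four, up to iteration and conjugacy, they are the natural automorphisms of Hilbert schemes of K3 surfaces and of generalized Kummer varieties, together with one further family in dimension four. Every other loxodromic transformation preserves no algebraic geometric structure beyond the symplectic form. We also describe the invariant subvarieties of products of such transformations that dominate every factor.
\end{abstract}

\maketitle

\section*{Introduction}

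On a projective K3 surface, an automorphism of positive entropy that preserves a foliation comes from an abelian surface, by a theorem of Cantat and Favre \cite{CF}. Irreducible holomorphic symplectic (IHS) manifolds of higher dimension have a second supply of transformations with extra structure. These are the \emph{natural} automorphisms of Boissi\`ere \cite{Boi}, induced on the Hilbert scheme $S^{[n]}$ by an automorphism of the surface $S$. They preserve no fibration, and neither does any birational transformation of a projective IHS manifold that is \emph{loxodromic}, that is, of spectral radius $>1$ on $H^2$ (Lo Bianco \cite{LB}). They do preserve one on the cover $S^n$. In this article we show that this property recognizes natural automorphisms among all loxodromic transformations of all projective IHS manifolds.

Let $f$ be a loxodromic birational transformation of a projective IHS manifold $X$ of dimension $2n\geq4$, of known or unknown deformation type. We prove that:
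\begin{itemize}
\item $f$ is imprimitive on a generically finite cover, or preserves a web, if and only if an iterate of $f$ is conjugate to a natural automorphism of a Hilbert scheme or of a generalized Kummer variety, or to an induced automorphism of a fourfold of Fujiki (Theorem \ref{th:main});
\item in all other cases $f$ preserves no algebraic geometric structure, of any order, beyond those defined by the symplectic form (Theorem \ref{th:main} and Corollary \ref{cor:jets});
\item in these other cases, the invariant subvarieties of a product that dominate every factor are built from finite correspondences between pairs of factors (Theorem \ref{th:prod}).
\end{itemize}
The theorem of Cantat and Favre extends as a consequence (Corollary \ref{cor:fol}).

Earlier criteria for naturality start from a given Hilbert scheme and ask whether its exceptional divisor is preserved: see Boissi\`ere and Sarti \cite{BoS} for K3 surfaces, and Bansal, Sarkar and Vats \cite{BSV} and Sarkar \cite{Sar} for other surfaces. Here the Hilbert scheme is part of the conclusion. The second statement says that the Malgrange groupoid of $f$ is as large as possible (see \cite{CL,CR} for this notion). The third is an analogue of the theorem of Medvedev and Scanlon \cite{MS} on polynomial maps.

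Section \ref{s:def} contains the main statement. In Section \ref{s:model} we contract the periodic divisors of $f$ and show that invariant structures are controlled by the holonomy of the resulting singular variety. This rests on \cite{GGK,HP}; singular Ricci-flat metrics were used in K3 dynamics by Filip and Tosatti \cite{FT}. In Section \ref{s:dec} we determine the cases where this holonomy is reducible. The quotients that arise there were considered by Fujiki \cite{Fuj}, Menet \cite{Men} and Andreatta and Wi\'sniewski \cite{AW}. Section \ref{s:inv} gives the consequences and some examples.

\section{Symplectic varieties and natural automorphisms}\label{s:def}

\subsection{Notation and definitions}

We work over $\IC$. Throughout, $X$ is a projective IHS manifold of dimension $2n\geq4$, with symplectic form $\sigma$ and Beauville--Bogomolov form $q$. A birational transformation $f$ of $X$ is an isomorphism in codimension one, acts on $(\NS(X),q)$ as an isometry, and multiplies $\sigma$ by a root of unity (see \cite{Bea,Huy}). We assume that $f$ is loxodromic, with spectral radius $\lambda>1$. Our statements are unaffected by passing to an iterate, so we also assume that $f^*\sigma=\sigma$.

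A closed subset of a bundle over $X$ is \emph{horizontal} if it is nonempty and all its components dominate $X$. If $f$ lifts to the bundle, it acts on the horizontal subsets. An object is \emph{periodic} if it is invariant under a positive iterate of $f$.

A \emph{web} is a horizontal subset of the Grassmann bundle $\mathrm{Gr}(k,T_X)$, with $0<k<2n$, which is generically finite over $X$. No integrability is required.

Let $G_r$ be the group of $r$-jets of symplectic automorphisms of the germ $(\IC^{2n},0)$. It is a connected algebraic group. Its Lie algebra is the truncated Poisson algebra $\bigoplus_{j=2}^{r+1}\Sym^j$, where $\Sym^j$ denotes the homogeneous polynomials of degree $j$. Thus $G_1=\Sp_{2n}(\IC)$ and $G_2=G_1\ltimes\Sym^3$. The $r$-jets of Darboux charts $(\IC^{2n},0)\to X$ form an algebraic principal $G_r$-bundle $R_r\to X$, to which $f$ lifts $G_r$-equivariantly.

\begin{definition}
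We say that $f$ is \emph{virtually imprimitive} if there are a dominant generically finite map $\widetilde X\dashrightarrow X$ and a dominant map $\widetilde X\dashrightarrow B$, with $0<\dim B<2n$, such that an iterate of $f$ lifts to a birational transformation of $\widetilde X$ which descends to a birational transformation of $B$.
\end{definition}

\subsection{Special transformations}

For an abelian surface $A$, let $A_0^{n+1}$ be the kernel of the sum $A^{n+1}\to A$. The quotient $A_0^{n+1}/\kS_{n+1}$ is birational to the generalized Kummer variety $K_n(A)$.

\begin{definition}\label{def:special}
We say that $f$ is \emph{special} if a positive iterate of $f$ is birationally conjugate to one of the following maps:
\begin{enumerate}
\item[(H)] the automorphism of $S^n/\kS_n$ induced by an automorphism of a K3 surface $S$;
\item[(K)] the automorphism of $A_0^{n+1}/\kS_{n+1}$ induced by $x\mapsto u(x)+a$, where $u$ is a group automorphism of an abelian surface $A$ and $(n+1)a=0$;
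\item[(F)] for $n=2$, the automorphism of $S^2/(F\times\kS_2)$ induced by an automorphism of a K3 surface $S$ commuting with $F$, where $F\cong(\IZ/2)^4$ acts symplectically on $S$ and diagonally on $S^2$.
\end{enumerate}
\end{definition}

Cases (H) and (K) are the natural automorphisms of \cite{Boi} and \cite{BNS}. Case (F) cannot be omitted (Example \ref{ex:fujiki}).

\begin{theorem}\label{th:main}
Let $f$ be a loxodromic birational transformation of a projective IHS manifold of dimension at least four. The following are equivalent:
\begin{enumerate}
\item $f$ is special;
\item $f$ is virtually imprimitive;
\item $f$ preserves a web;
\item for some $r\geq1$, the bundle $R_r$ contains a periodic horizontal subvariety other than itself.
\end{enumerate}
\end{theorem}

Three implications are elementary. For $(1)\Rightarrow(2)$, use the first projection of $S^n$, $A_0^{n+1}$ or $S^2$. For $(2)\Rightarrow(3)$, the tangent spaces to the fibres of $\widetilde X\dashrightarrow B$ define a periodic web on $X$; take the union of its images under the powers of $f$. For $(3)\Rightarrow(4)$, consider the frames in $R_1$ whose first vector lies in a subspace of the web. The implication $(4)\Rightarrow(1)$ occupies Sections \ref{s:model} and \ref{s:dec}.

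\subsection{Recollections on symplectic varieties}

A normal variety is \emph{symplectic} if its smooth locus carries a symplectic form that extends holomorphically to a resolution. A cover is \emph{quasi-\'etale} if it is finite and \'etale in codimension one. A projective symplectic variety is \emph{irreducible symplectic} if, on each of its quasi-\'etale covers, the algebra of reflexive forms is generated by the symplectic form. A \emph{reflection} is a nontrivial symplectic automorphism of finite order that fixes pointwise a subvariety of codimension two.

Let $Y$ be a projective symplectic variety. We use the following results.

\smallskip
\textbf{(R1)} \emph{If $Y$ is birational to $X$, it has a crepant resolution $X'\to Y$ with $X'$ a projective IHS manifold, and the image of each exceptional prime divisor has codimension two.} Indeed, a $\IQ$-factorial terminalization $X'$ exists \cite{BCHM}, is connected to $X$ by flops \cite{Kaw}, and hence is smooth \cite{Nam}. The resolution is semismall \cite{Kal06}.

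\smallskip
\textbf{(R2)} Suppose that $Y$ has a projective crepant resolution and is locally isomorphic at some point to $(V/\Gamma,0)$, with $\Gamma\subset\Sp(V)$ finite and $\dim V=2n$. Then $V/\Gamma$ has a projective symplectic resolution \cite{Kal03}, and $\Gamma$ is generated by reflections \cite{Ver}. If $\Gamma$ is symplectically irreducible, the classification of \cite{Bel,BS,Yam,BST1,BST2} gives:
\begin{enumerate}
\item[(a)] if $n\geq3$, then $\Gamma$ is $\kS_{n+1}$ acting on two copies of its standard representation, or $K\wr\kS_n$ acting on $(\IC^2)^n$, with $1\neq K\subset\SL_2(\IC)$;
\item[(b)] if $n=2$ and $\Gamma$ preserves a Lagrangian subspace, it acts there as one of the complex reflection groups $\kS_3$, $\mu_m\wr\kS_2$ or the Shephard--Todd group number four, which we denote by $\mathsf T$;
\item[(c)] if $n=2$ and $\Gamma$ permutes two complementary symplectic planes, it is one of the groups in (b), a group $K\wr\kS_2$, or the group $Q_8\times_{\IZ/2}D_8$ of order $32$ and exponent $4$.
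\end{enumerate}
All reflections of $\mathsf T$ have order three, its image in $\PGL_2$ is $\kA_4$, and its commutator subgroup is $Q_8$.

\smallskip
\textbf{(R3)} \emph{There is a Galois quasi-\'etale cover $M\to Y$ where $M$ is a product of an abelian variety and of irreducible symplectic varieties $M_i$.} Without the word Galois this is the decomposition theorem \cite[Theorem 1.5]{HP}. By \cite[Theorem 1.5]{GKP} we may assume that all quasi-\'etale covers of $M_i$ are \'etale. Such a cover has the same $\chi(\mathcal O)=\frac12\dim M_i+1$, so it is trivial. Passing to the Galois closure then changes only the abelian factor.

\smallskip
\textbf{(R4)} An ample divisor $H$ on $Y$ determines a Ricci-flat K\"ahler metric on $Y_\reg$. By \cite{GGK}, its restricted holonomy is the product of the compact symplectic groups of the factors $M_i$. Moreover every holomorphic tensor on $Y_\reg$ is parallel, and the reflexive tensor powers of $T_Y$ are $H$-polystable of degree zero \cite[Theorem A and \S8]{GGK}. Hence \emph{a saturated subsheaf of $H$-degree zero of a reflexive tensor sheaf is parallel}, being the image of a holomorphic projector.

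\smallskip
\textbf{(R5)} If $T_{Y_\reg}$ has a flat holomorphic connection, then $Y$ has a quasi-\'etale cover which is an abelian variety \cite[Corollary 1.16]{GKP}.

\smallskip
\textbf{(R6)} A nontrivial symplectic automorphism of finite order of a K3 surface has finitely many fixed points, and at least two. It has $8$, $6$ or $4$ if its order is $2$, $3$ or $4$ \cite{Nik}.

\section{The model of a loxodromic transformation}\label{s:model}

\subsection{Contraction of the periodic divisors}

\begin{proposition}\label{prop:model}
There are a projective symplectic variety $Y$ birational to $X$ and an ample divisor $H$ on $Y$ such that:
\begin{enumerate}
\item $f$ acts on $Y$ as an isomorphism in codimension one;
\item every periodic class in $\Cl(Y)$ has $H$-degree zero;
\item $\Cl(Y)_\IR$ contains a class $\theta_+$ of positive degree with $f^*\theta_+=\lambda\theta_+$.
\end{enumerate}
In particular $Y$ contains no periodic divisor, and every periodic rational function is constant.
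\end{proposition}

\begin{proof}
We use the following properties of $q$ \cite{Huy,Bou}. It is hyperbolic on $\NS(X)$, and the classes of its positive cone are big. It is positive on a pair formed by an ample class and a prime divisor, and nonnegative on two distinct prime divisors. Finally, $D\cdot L^{2n-1}$ is a fixed positive multiple of $q(L)^{n-1}q(L,D)$.

For an ample class $h$, put $\theta_\pm=\lim_m\lambda^{-m}(f^{\pm m})^*h$ and $\theta=\theta_++\theta_-$. The $\theta_\pm$ are independent isotropic eigenvectors, so $\theta$ lies in the positive cone. We have $q(\theta_\pm,D)\geq0$ for every prime divisor $D$, since $q((f^m)^*h,D)=q(h,f^m_*D)>0$.

Write $\theta=\alpha+\sum a_iE_i$ with $\alpha$ a real ample class, $a_i>0$ and $E_i$ prime. The set $\cE$ of prime divisors orthogonal to $\theta$ is contained in $\{E_i\}$. It is also the set of prime divisors orthogonal to both $\theta_+$ and $\theta_-$, so $f$ permutes it. Let $P\subset\NS(X)_\IQ$ be the subspace of periodic classes. It contains $\cE$ and is orthogonal to $\theta_\pm$.

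Choose a rational class $L\in P^\perp$ close to $\theta$. Then $q(L)>0$ and $L-\sum a_iE_i$ is ample. Hence $q(L,D)\geq0$ for every prime divisor $D$, with equality exactly when $D\in\cE$. By \cite{BCHM} the big class $L$ has an ample model $X\dashrightarrow Y$. This is a birational contraction, so $Y$ is symplectic. Let $\pi\colon X'\to Y$ be given by (R1), and identify divisors on $X$ and $X'$. After scaling $L$ we have $L=\pi^*H+N$, with $H$ ample and $N$ effective and exceptional. Then $q(\pi^*H,N)=0$, so $q(N)=q(L,N)\geq0$. As $q$ is hyperbolic, $N=0$.

The exceptional prime divisors of $\pi$ are therefore the members of $\cE$, which gives (1). It follows that $\Cl(Y)_\IQ$ is equivariantly isomorphic to $\cE^\perp\subset\NS(X)_\IQ$, and that the degree is a positive multiple of $q(L,\cdot)$. This gives (2) and (3).
\end{proof}

We call $Y$ a \emph{model} of $f$.

\subsection{Invariant subsets of tensor bundles}

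We state the next result for products, with a view to Section \ref{s:inv}.

\begin{proposition}\label{prop:hol}
Let $Y$ be a product of models of loxodromic transformations $f_i$, and let $f=\prod f_i$. Let $E$ be a tensor bundle on $Y_\reg$ and $W\subset E$ a periodic horizontal subset. Then the fibres of $W$ are invariant under the holonomy group.
\end{proposition}

\begin{proof}
The factors have no irregularity, so $\Cl(Y)$ is the sum of their class groups. Assertions (1) and (2) of Proposition \ref{prop:model} thus hold on $Y$ for the sum of the polarizations.

Let $\cI_k\subset\bigoplus_{j\leq k}\Sym^jE^\vee$ be the sheaf of polynomial functions of degree at most $k$ that vanish on $W$. For large $k$ it defines $W$. It is saturated because $W$ is horizontal, and its determinant is periodic because $W$ is. So it has degree zero, and it is parallel by (R4).
\end{proof}

\subsection{Jets of higher order}

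\begin{lemma}\label{lem:const}
Let $g$ be a birational transformation of a variety $U$ with no nonconstant periodic rational function, and let $J$ be a quasi-projective variety. An irreducible closed subset of $U\times J$ which dominates $U$ and is periodic under $g\times\mathrm{id}$ has the form $U\times J_0$.
\end{lemma}

\begin{proof}
Embed $J$ in a projective space. The Chow point of the closure of the fibre over a general point of $U$ is a periodic rational map on $U$, so it is constant.
\end{proof}

\begin{proposition}\label{prop:jets}
If a model $Y$ of $f$ has an irreducible symplectic quasi-\'etale cover, then the only periodic horizontal subvariety of $R_r$ is $R_r$.
\end{proposition}

\begin{proof}
We may assume that $r\geq2$. Let $W$ be an irreducible periodic horizontal subvariety of minimal dimension, and let $\Gamma\subset G_r$ be its stabilizer. Replace $f$ by an iterate that preserves $W$.

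We first show, as in Picard--Vessiot theory, that a general fibre $W_x$ is a single $\Gamma$-orbit. Consider the constructible set
\[
\Omega=\{(x,h)\in X\times G_r\mid W_x\cap W_xh^{-1}\neq\emptyset\}.
\]
The components of $\overline\Omega$ that dominate $X$ are permuted by $f\times\mathrm{id}$. By Lemma \ref{lem:const} each has the form $X\times J_0$. For general $h\in J_0$, the set $W\cap Wh^{-1}$ has a horizontal component, and that component is periodic. Minimality gives $h\in\Gamma$. Thus $J_0\subset\Gamma$, as required. It remains to prove that $\Gamma=G_r$.

By (R4) the restricted holonomy is Zariski dense in $\Sp(T_yY)$. Proposition \ref{prop:hol}, applied inside $T^{\oplus2n}$, shows that $W$ dominates $R_1$. So $\Gamma$ maps onto $G_1$. Let $\Gamma_2$ be its image in $G_2$. Then $\Gamma_2\cap\Sym^3$ is a subrepresentation of the irreducible $G_1$-module $\Sym^3$.

Suppose that it is zero. Then $\Gamma_2$ is a Levi subgroup, and after translating $W$ we may assume that it is the group of linear symplectic maps. The image of $W$ in $R_2$ now prescribes, at a general point, the $2$-jet of a Darboux chart up to a linear change. This defines an $f$-invariant rational connection $\nabla$ on the tangent bundle with $\nabla\sigma=0$: its Christoffel symbols vanish at that point in that chart. The polar divisor of $\nabla$ on $Y_\reg$ is invariant, hence empty, so $\nabla$ is holomorphic on $Y_\reg$. Its curvature is a holomorphic section of $\Lambda^2\Omega^1\otimes\Sym^2\Omega^1$, parallel by (R4). This representation of the symplectic group has no invariant vector, so $\nabla$ is flat. By (R5), $Y$ has an abelian quasi-\'etale cover. This is impossible, since no quasi-\'etale cover of an irreducible symplectic variety carries a nonzero reflexive $1$-form.

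Therefore $\Gamma_2=G_2$. Let $\mathfrak u=\bigoplus_{j=3}^{r+1}\Sym^j$. By irreducibility $\{\Sym^3,\Sym^j\}=\Sym^{j+1}$, so $\mathfrak u/[\mathfrak u,\mathfrak u]=\Sym^3$. The subalgebra $\mathfrak u\cap\operatorname{Lie}\Gamma$ maps onto this quotient. As $\mathfrak u$ is nilpotent, it equals $\mathfrak u$. Hence $\Gamma=G_r$.
\end{proof}

\section{Study of the decomposable models}\label{s:dec}

\subsection{Preliminaries on Galois covers}

Let $Y$ be a model of $f$, and let $M\to Y$ be any Galois quasi-\'etale cover, with group $G$. The $G$-invariant reflexive $2$-forms on $M$ descend to $Y$ and extend to $X$. So they are the multiples of $\sigma$.

\begin{lemma}\label{lem:refl}
The group $G$ is generated by reflections.
\end{lemma}

\begin{proof}
Let $G_0$ be the normal subgroup generated by the reflections. Let $X'\to Y$ be as in (R1), and let $X''$ be the normalization of $X'$ in $\IC(M)$. Suppose that $g\neq1$ fixes pointwise a prime divisor of $X''$. Since $M\to Y$ is quasi-\'etale, this divisor lies over an exceptional divisor of $X'\to Y$. Its image in $M$ has codimension two by (R1), so $g\in G_0$. Hence $X''/G_0\to X'$ is unramified in codimension one. By purity it is \'etale, and $X'$ is simply connected.
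\end{proof}

\begin{lemma}\label{lem:lift}
An iterate of $f$ lifts to a birational transformation $\tilde f$ of $M$ commuting with $G$.
\end{lemma}

\begin{proof}
Since $\pi_1(Y_\reg)$ is finitely generated, $Y$ has finitely many quasi-\'etale covers of a given degree. They are permuted by $f$, which is an isomorphism in codimension one. So an iterate lifts to $M$. The lift normalizes $G$, and a power of it centralizes $G$.
\end{proof}

\begin{lemma}\label{lem:factors}
A birational transformation of a product $\prod M_i$ of irreducible symplectic varieties is a product of birational maps $M_i\dashrightarrow M_{\tau(i)}$, for some permutation $\tau$.
\end{lemma}

\begin{proof}
It acts on the space of reflexive $2$-forms, which is $\bigoplus\IC\sigma_i$. The maximal kernels of nonzero forms are the $\ker\sigma_i$. These foliations are therefore permuted, and their leaves are the fibres of the projections.
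\end{proof}

Now take $M$ as in (R3). The group $G$ preserves the common kernel of the $1$-forms and its $\sigma$-orthogonal. Hence it fixes the component of $\sigma$ on the abelian factor. So either $M$ is an abelian variety, or it has no abelian factor. We treat the second case first.

\subsection{Quotients of products}

\begin{proposition}\label{prop:product}
Suppose that $M=M_1\times\dots\times M_r$ with $r\geq2$, and that one of the following holds:
\begin{enumerate}
\item[(i)] the $M_i$ are irreducible symplectic;
\item[(ii)] the $M_i$ are abelian surfaces permuted by $G$, and for each $i$ some element of $G$ acts on $M_i$ alone, not by a translation.
\end{enumerate}
Then there are a normal subgroup $N\subset G$ and a K3 surface $S$ such that $M/N$ is birational to $S^n$. The group $G/N$ acts on $S^n$ as $\kS_n$, or else $n=2$ and it acts as the group $F\times\kS_2$ of Definition \ref{def:special}.
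\end{proposition}

\begin{proof}
\emph{Reduction to a power of a K3 surface.} In both cases $G$ permutes the factors and $\sigma=\sum\sigma_i$. The permutation action is transitive, since each orbit gives an invariant $2$-form. By Lemma \ref{lem:refl}, some reflection permutes the factors nontrivially. A cycle of length $l$ contributes at least $(l-1)\dim M_i$ to the codimension of a fixed locus. So the $M_i$ are surfaces and $r=n$. Moreover, a reflection either acts on a single factor, or is an involution that exchanges two factors and is the identity on the others.

Let $N_i\subset G$ consist of the elements acting on $M_i$ alone, and put $N=\prod N_i$. The symplectic surface $M_i/N_i$ has no $1$-form, so its minimal resolution $S_i$ is a K3 surface. The group $G'=G/N$ acts on $\prod S_i$, and no nontrivial element of $G'$ acts on a single factor. It is generated by involutions $(x_i,x_j)\mapsto(b^{-1}x_j,bx_i)$. Choose $n-1$ of them whose transpositions form a tree, and use them to identify all the $S_i$ with one surface $S$.

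Then $G'=D\rtimes\kS_n$, where $D\subset\Aut(S)^n$ is generated by elements $(b,b^{-1},1,\dots,1)$ and their conjugates under $\kS_n$. Let $F$ be the finite symplectic group generated by these $b$. If $F=1$ we are done, so assume that $F\neq1$. The variety $S^n/G'$ is symplectic and birational to $X$. By (R1), we may apply (R2) to the stabilizer of any point of $S^n$. Note that $D$ contains no reflection.

\smallskip
\emph{The case $n\geq3$.} The commutator of $(b,b^{-1},1,\dots)$ and $(c,1,c^{-1},\dots)$ acts on the first factor alone, so it is trivial. Thus $F$ is abelian and $D=\{(a_i)\in F^n\mid\prod a_i=1\}$. If $x_1,\dots,x_n$ lie in distinct $F$-orbits, the stabilizer of $(x_1,\dots,x_n)$ is contained in $D$. Being generated by reflections, it is trivial. We contradict this, taking the unspecified $x_i$ to be general.

If $F=\langle a\rangle$ is cyclic, take two distinct fixed points $x_1,x_2$ of $a$ and the element $(a,a^{-1},1,\dots)$. Otherwise $F$ contains a subgroup $\langle a_1,a_2\rangle\cong(\IZ/p)^2$. Put $a_3=(a_1a_2)^{-1}$ and choose $x_i\in\Fix(a_i)$ for $i\leq3$. Stabilizers in $F$ are constant along orbits and are cyclic, being finite abelian subgroups of $\SL_2(\IC)$. So $x_1,x_2,x_3$ lie in distinct orbits, and $(a_1,a_2,a_3,1,\dots)$ gives the contradiction.

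\smallskip
\emph{The case $n=2$: stabilizers.} Here $D$ is the graph of an automorphism $a\mapsto a'$ of $F$. For $x,y\in S$, let $\Gamma$ be the stabilizer of $(x,y)$ and put
\[
K=\{a\in F\mid ax=x,\ a'y=y\}\cong\Gamma\cap D.
\]
Suppose that $K\neq1$. Then $\Gamma$ contains reflections, so $[\Gamma:K]=2$ and $y\in Fx$. All these reflections have order two, since $K$ acts freely on the nonzero tangent vectors at $(x,y)$. If $\Gamma$ is reducible, it is $\mu_2\times\mu_2$. Otherwise it is $\kS_3$, $\mu_2\wr\kS_2$ or $Q_8\times_{\IZ/2}D_8$, by (R2c). The last is impossible because $\SL_2(\IC)$ has no subgroup of order $16$ and exponent $4$. Hence $|K|\leq4$.

Taking $x\in\Fix(a)$ and $y\in\Fix(a')$, we see that \emph{every $a\neq1$ has order at most four, and $\Fix(a)$ lies in one $F$-orbit}. A stabilizer $F_x\subset\SL_2(\IC)$ is therefore cyclic or isomorphic to $Q_8$. Now any group $Q_8$ acting symplectically on $S$ has a fixed point: its three subgroups of order four each fix four of the eight fixed points of its centre, so two of them share one. If $F_x\cong Q_8$, a fixed point $y$ of its image under $a\mapsto a'$ would give $|K|=8$. So every $F_x$ is cyclic of order at most four.

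Let $C\subset F$ have prime order. Since stabilizers are cyclic, the normalizer of $C$ acts transitively on $\Fix(C)$, with stabilizers $F_x$. By (R6) we obtain:
\begin{itemize}
\item a subgroup of order three has a normalizer of order $18$;
\item an involution has a centralizer of order $32$ if it is a square, and $16$ if it is not;
\item an involution that is a square has exactly four square roots.
\end{itemize}
For the last point, note that its eight fixed points are partitioned by the fixed loci of the cyclic groups of order four containing it. It follows that the Sylow $2$-subgroups of $F$ have order $16$ or $32$.

\smallskip
\emph{The case $n=2$: the group $F$.} Suppose that $3$ divides $|F|$. Then $F$ contains $(\IZ/3)^2$, has no element of order six, and is solvable by Burnside's theorem. Let $E$ be a minimal normal subgroup. If $E$ is a $2$-group, then $(\IZ/3)^2$ acts freely on $E\setminus\{1\}$, which a noncyclic abelian group cannot do. If $E$ is a $3$-group, then $|E|\leq9$, and a Sylow $2$-subgroup acts freely on $E\setminus\{1\}$. This is also impossible. So $|F|$ is $16$ or $32$.

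Suppose that $|F|=32$. An involution is then central if and only if it is a square. So the squares form a nontrivial central subgroup $Z$, and $F/Z$ is elementary abelian. Squaring induces a quadratic map $s\colon F/Z\to Z$, whose polarization is the commutator. It takes each nonzero value $4/|Z|$ times.

If $|Z|=2$, then $s$ is a nonzero quadratic form on $\IF_2^4$ supported on two points. But such a form is nonzero on at least four points. If $|Z|=4$, then $s$ vanishes on four nonzero vectors $v\in\IF_2^3$. Each comes from a noncentral involution, which has exactly two conjugates. So $v$ lies in the radical of the polarization of $\varphi\circ s$ for one of the three nonzero linear forms $\varphi$ on $Z$. Each $\varphi\circ s$ is supported on two points, so it is not linear, and its radical contains only one nonzero vector. This accounts for at most three vectors $v$, a contradiction.

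Hence $|F|=16$ and no involution is a square, so $F\cong(\IZ/2)^4$. The generators $(b,b^{-1})$ of $D$ are diagonal, and $G'=F\times\kS_2$.
\end{proof}

\subsection{Quotients of abelian varieties}\label{ss:ab}

Let $M=V/\Lambda$ be an abelian variety. Dividing by the translations in $G$, we may assume that $G$ acts faithfully on $V$ through its linear parts. We give $V$ a quaternionic Hermitian structure, compatible with $\sigma$ and invariant under $G$. Since $\sigma$ is the only invariant $2$-form, $V$ is irreducible over $\IH$.

The map $\tilde f$ of Lemma \ref{lem:lift} is affine, and its linear part is symplectic and commutes with $G$. By Proposition \ref{prop:model}(3), it has an eigenvalue $\mu$ with $|\mu|>1$. The eigenspaces $V^+$ and $V^-$ of $\mu$ and $\mu^{-1}$ are isotropic $G$-modules. Any nonzero complex submodule spans $V$ over $\IH$, so it has dimension at least $n$. Hence
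\begin{equation}\label{eq:lag}
V=V^+\oplus V^-,\qquad V^\pm\text{ Lagrangian and irreducible under }G.
\end{equation}

Let $\widetilde G$ be the group of affine maps of $V$ that lift elements of $G$, and let $G_p$ be the stabilizer of $p\in V$. We view $G_p$ as a subgroup of $G$; by (R1) we may apply (R2) to it. A reflection of $\widetilde G$ fixes a \emph{mirror}, which is a translate of $\ell^\perp$ for a quaternionic line $\ell$, its \emph{root line}. Mirrors with independent root lines always meet.

A set of lines is \emph{connected} if it cannot be split into two nonempty, mutually orthogonal subsets. A group generated by reflections is irreducible over $\IH$ exactly when its root lines are connected and span $V$. For lines $\ell,\nu$ spanned by unit vectors $x,y$, put $c(\ell,\nu)=|\langle x,y\rangle|^2$.

\begin{lemma}\label{lem:lines}
Let $n\geq3$, let $\Gamma$ be one of the groups of {\rm(R2a)}, and let $\nu$ be a line. Assume that the set $\mathcal L$ of root lines of $\Gamma$ orthogonal to $\nu$ is connected and spans $\nu^\perp$. Let $\rho\in\Gamma$ be a reflection whose root line $\ell$ is neither equal nor orthogonal to $\nu$.
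\begin{enumerate}
\item If $\Gamma=\kS_{n+1}$, then $\rho^2=1$ and $c(\ell,\nu)=\frac{n+1}{2n}$.
\item If two lines of $\mathcal L$ satisfy $c=\frac12$, then $\rho^2=1$ and $c(\ell,\nu)=\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $V=\{y\in\IH^{n+1}\mid\sum y_i=0\}$ and the roots are the $e_i-e_j$. The hypothesis says that a generator of $\nu$ has $n$ equal coordinates. So $\nu$ is spanned by some $\omega_i=e_i-\frac1{n+1}\sum e_j$. For a unit vector $x\in V$ we have
\begin{equation}\label{eq:c}
c(x\IH,\omega_i\IH)=\tfrac{n+1}{n}|x_i|^2,
\end{equation}
and the assertion follows.

(2) The value $\frac12$ does not occur between root lines of $\kS_{n+1}$, so $\Gamma=K\wr\kS_n$. Its roots are the $e_i$ and the $e_i-e_jk$ with $k\in K$, and the latter belong to reflections of order two. Let $y$ span $\nu$. If no $y_i$ vanishes, then $\mathcal L$ contains no coordinate axis and at most one line for each pair $\{i,j\}$, so the value $\frac12$ does not occur in $\mathcal L$. Hence some $y_i$ vanishes. The lines of $\mathcal L$ supported on the vanishing coordinates are orthogonal to all other lines of $\mathcal L$, so there are no others. Since they span $\nu^\perp$, the line $\nu$ is a coordinate axis. The assertion follows.
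\end{proof}

\begin{proposition}\label{prop:abelian}
The abelian Galois cover $M\to Y$ can be chosen so that either hypothesis {\rm(ii)} of Proposition \ref{prop:product} holds, or $M=A_0^{n+1}$ and $G=\kS_{n+1}$.
\end{proposition}

\begin{proof}
It suffices to show that one of the following holds:
\begin{enumerate}
\item[($\alpha$)] $G$ permutes $n$ mutually orthogonal root lines $V_1,\dots,V_n$;
\item[($\beta$)] $G=G_p$ for some $p$, and this group is $\kS_{n+1}$ acting as in (R2).
\end{enumerate}
Indeed, a root line is the image of $\rho-1$ for the linear part $\rho$ of a reflection, so it meets $\Lambda$ in a lattice. In case ($\alpha$), the cover $\prod V_i/(\Lambda\cap V_i)\to Y$ is Galois and satisfies (ii).

In case ($\beta$), take $p$ as origin and put $\Lambda'=\sum_\ell(\Lambda\cap\ell)$, the sum being over the root lines. A reflection of $\widetilde G=\Lambda\rtimes\kS_{n+1}$ has its translation part in its root line, so it lies in $\Lambda'\rtimes\kS_{n+1}$. Lemma \ref{lem:refl}, applied to $V/\Lambda'\to Y$, gives $\Lambda=\Lambda'$. The roots are permuted transitively, so $\Lambda$ is the tensor product of the root lattice of $\kS_{n+1}$ with a lattice $\Lambda_0\subset\IC^2$. Thus $M=A_0^{n+1}$ with $A=\IC^2/\Lambda_0$.

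\smallskip
\emph{The case $n\geq3$.} By Lemma \ref{lem:refl} and irreducibility, there is a connected set of $n$ independent root lines. The corresponding mirrors meet at a point $p$, and $G_p$ is irreducible.

Suppose first that some irreducible stabilizer $G_p$ is $K\wr\kS_n$, and use its coordinates $V=\IH^n$. Let $\rho$ be a reflection of $\widetilde G$ whose root line is not a coordinate axis, and let $x$ be a unit root. Whenever $x_i\neq0$, the mirror of $\rho$ meets $p+e_i\IH$ at a point $p'$. The group $G_{p'}$ contains $\rho$ and $K\wr\kS_{n-1}$, so it is irreducible. Lemma \ref{lem:lines}(2) applies with $\nu=e_i\IH$, and gives $\rho^2=1$ and $|x_i|^2=\frac12$. So $x$ has exactly two nonzero coordinates, of equal norm, and $\rho$ exchanges the two corresponding axes. Thus all reflections permute the axes, and ($\alpha$) holds.

Otherwise every irreducible stabilizer is $\kS_{n+1}$. Fix one, $G_p$, and use the coordinates of Lemma \ref{lem:lines}(1). Let $\rho$ be any reflection, with unit root $x$. If $x_i\neq0$ and $x\notin\omega_i\IH$, intersect the mirror of $\rho$ with $p+\omega_i\IH$. As before, Lemma \ref{lem:lines}(1) and \eqref{eq:c} give $\rho^2=1$ and $|x_i|^2=\frac12$. This excludes $x\in\omega_j\IH$, since then $|x_i|^2=\frac1{n(n+1)}$ for $i\neq j$. So $x$ has exactly two nonzero coordinates, and their sum is zero. The linear part of $\rho$ therefore lies in $G_p$, and ($\beta$) holds.

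\smallskip
\emph{The case $n=2$.} By \eqref{eq:lag}, $G$ is an irreducible complex reflection group on $V^+$. It is generated by the set $\mathcal R$ of linear parts of reflections of $\widetilde G$. By (R2b), each stabilizer is a product of two cyclic groups, $\kS_3$, $\mu_m\wr\kS_2$ or $\mathsf T$, and its reflections belong to $\mathcal R$. Two noncommuting elements of $\mathcal R$ lie in an irreducible stabilizer. An element without eigenvalue $1$ has a fixed point, so it also lies in a stabilizer. In particular:
\begin{itemize}
\item[($*$)] if $\mathcal R$ consists of involutions, every element of $G$ without eigenvalue $1$ has order at most four.
\end{itemize}

Suppose that $G$ is monomial in some basis of $V^+$. If $\mathcal R$ contains a diagonal element, ($\alpha$) holds. If not, $G$ is generated by antidiagonal involutions, so it is dihedral, of order $6$ or $8$ by ($*$). Order $6$ gives ($\beta$). In order $8$, the two eigenlines of any element of $\mathcal R$ are permuted transitively by $G$, which gives ($\alpha$).

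It remains to exclude the case where the image $\overline G$ of $G$ in $\PGL(V^+)$ is $\kA_4$, $\kS_4$ or $\kA_5$. If $\mathcal R$ consists of involutions, then $\overline G\neq\kA_4$. So $[G,G]\subset\SL(V^+)$ contains the binary tetrahedral group, hence an element of order six. This contradicts ($*$).

Let $\rho\in\mathcal R$ have order at least three. It does not commute with all its conjugates, since $G$ is not monomial. Two noncommuting reflections of order at least three can only lie in a stabilizer $\mathsf T$. So $\rho$ has order three, and $G$ contains a stabilizer $\mathsf T$.

Suppose that $\mathcal R$ also contains an involution $\tau$. It commutes with no reflection $\rho\in\mathsf T$, since $\overline G$ has no element of order six. So $\tau$ and $\rho$ lie in some $\mu_m\wr\kS_2$, where $\tau$ exchanges the eigenlines of $\rho$. The rotation of $\IR^3$ defined by $\tau$ would then reverse all four axes of a tetrahedron, which is absurd.

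Thus all elements of $\mathcal R$ have order three, and any two that do not commute lie in a copy of $\mathsf T$. The group $\kS_4$ is not generated by $3$-cycles. In $\kA_5$ all $3$-cycles are conjugate, and two of them generate. So $\overline G=\kA_4$ and $[G,G]=Q_8$. The element $-1\in Q_8$ has $256$ fixed points on $M$. The stabilizer of each contains $-1$ and is generated by reflections of order three, so it is a copy of $\mathsf T$ and contains $[G,G]$. But an element of order four of $Q_8$ has only $16$ fixed points on $M$. This is a contradiction.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:main}}

Assume (4). Let $Y$ be a model of $f$ and let $M\to Y$ be as in (R3). By Proposition \ref{prop:jets}, $M$ is not irreducible symplectic. So it is an abelian variety or a product of at least two irreducible symplectic varieties. By Proposition \ref{prop:abelian}, we may assume either that Proposition \ref{prop:product} applies, or that $(M,G)=(A_0^{n+1},\kS_{n+1})$. Let $\tilde f$ be given by Lemma \ref{lem:lift}.

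In the first case, $\tilde f$ descends to a birational transformation of $S^n$ commuting with $G/N$. By Lemma \ref{lem:factors}, a power of it has the form $(g_1,\dots,g_n)$, and the $g_i$ are automorphisms because $S$ is minimal. Commutation with $\kS_n$ shows that the $g_i$ are equal. If $G/N=F\times\kS_2$, they also commute with $F$. This is case (H) or (F).

In the second case, $\tilde f$ is an affine automorphism of $A_0^{n+1}$ commuting with $\kS_{n+1}$. By Schur's lemma, its linear part is induced by a group automorphism $u$ of $A$. Its translation part is fixed by $\kS_{n+1}$, so it is $(a,\dots,a)$ with $(n+1)a=0$. This is case (K). \qed

\section{Study of the invariant subvarieties}\label{s:inv}

\subsection{Foliations and differential equations}

\begin{corollary}\label{cor:fol}
Suppose that an iterate of $f$ preserves a distribution of rank strictly between $0$ and $2n$, for instance a foliation. Then $f$ is special, and an iterate of $f$ is birationally a finite quotient of an affine automorphism of an abelian variety. The distribution is the image of the stable or of the unstable linear foliation. In particular it is integrable and Lagrangian.
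\end{corollary}

\begin{proof}
A distribution is a web, so $f$ is special. On a model $Y$, the distribution is a saturated subsheaf of $T_Y$ with periodic determinant. It is therefore parallel. Pull it back to the cover $M$ of (R3).

If $M$ were a product of irreducible symplectic varieties, the pull-back would be a sum of some of the $T_{M_i}$, by (R4). This is impossible, as $G$ permutes the factors transitively. So $M$ is abelian, and the pull-back is a linear subspace of $V$ invariant under $G$ and under a power of $\tilde f$. By \eqref{eq:lag} it is $V^+$ or $V^-$.
\end{proof}

Any natural bundle of finite order on $X$, such as a bundle of jets of submanifolds, has the form $R_r\times^{G_r}J$ for a quasi-projective $G_r$-variety $J$. Its subvarieties are systems of algebraic differential equations.

\begin{corollary}\label{cor:jets}
If $f$ is not special, every irreducible periodic horizontal subvariety of $R_r\times^{G_r}J$ has the form $R_r\times^{G_r}J_0$, with $J_0\subset J$ stable under $G_r$.
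\end{corollary}

\begin{proof}
A periodic rational function on $R_r$ is constant on the fibres over $X$; otherwise a general level set would have a horizontal component, contradicting Theorem \ref{th:main}. So it is constant, by Proposition \ref{prop:model}. The preimage of the given subvariety in $R_r\times J$ is irreducible and periodic, and it dominates $R_r$ by Theorem \ref{th:main}. Lemma \ref{lem:const} shows that it equals $R_r\times J_0$. It is $G_r$-stable, and hence so is $J_0$.
\end{proof}

For example, suppose that $f$ is not special and has a periodic point whose unstable manifold is Lagrangian and Zariski dense. The Zariski closure of the $r$-jets of this manifold is periodic and horizontal. So the manifold satisfies no algebraic differential equation other than those satisfied by all Lagrangian submanifolds of $X$.

\subsection{Subvarieties of products}

\begin{proposition}\label{prop:min}
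Suppose that $f$ is not special, and let $g$ be a birational transformation of any variety $B$. Let $Z\subsetneq B\times X$ be an irreducible subvariety, invariant under $g\times f$ and dominating both factors. Then $Z\to B$ is generically finite.
\end{proposition}

\begin{proof}
Otherwise the general fibres $Z_b\subset X$ have dimension $k$ with $0<k<2n$. Let $J_r$ be the variety of $r$-jets at $0$ of $k$-dimensional submanifolds of $\IC^{2n}$. Sending $(b,x)$ to the $r$-jet of $Z_b$ at $x$ defines a rational map $Z\dashrightarrow R_r\times^{G_r}J_r$. The closure of its image is invariant and horizontal. By Corollary \ref{cor:jets}, $G_r$ has an orbit of dimension at most $\dim Z$ in $J_r$, for every $r$.

Take a point of $J_r$, with $r\geq2$, and let $T$ be its tangent space. Let $l$ be a general linear form and $v$ its Hamiltonian vector, so that $l|_T\neq0$ and $v\notin T$. The symplectic maps $x\mapsto x+t\,l(x)^rv$ move the $r$-jet and fix the $(r-1)$-jet. By induction, every orbit in $J_r$ has dimension at least $r-1$. This is a contradiction for large $r$.
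\end{proof}

\begin{theorem}\label{th:prod}
Let $f_1,\dots,f_m$ be loxodromic birational transformations of projective IHS manifolds $X_1,\dots,X_m$ of dimension at least four, none of them special. Let $Z\subset\prod X_i$ be an irreducible subvariety, invariant under $\prod f_i$ and dominating each factor. Then there is a partition $\{1,\dots,m\}=\coprod_aP_a$ such that
\[
Z=\prod_aZ_a,\qquad Z_a\subset\prod_{i\in P_a}X_i,
\]
and each projection $Z_a\to X_i$, $i\in P_a$, is generically finite. Moreover, this projection is birational to a quasi-\'etale cover of a model of $f_i$.
\end{theorem}

\begin{proof}
Write $X_I=\prod_{i\in I}X_i$, and choose $I$ maximal such that $Z$ dominates $X_I$. Let $j\notin I$, and let $Z'$ be the image of $Z$ in $X_I\times X_j$. By Proposition \ref{prop:min}, $Z'\to X_I$ is generically finite.

The tangent spaces to the fibres of $Z'\to X_j$ thus define, at a general point of $X_I$, finitely many subspaces of the tangent space. Their union is an invariant horizontal subset of the tangent bundle. By the proof of Theorem \ref{th:main}, a model of each $f_i$ has an irreducible symplectic cover. So, by (R4) and Proposition \ref{prop:hol}, each of these subspaces is stable under $\prod_{i\in I}\Sp(T_{x_i}X_i)$. It is therefore a sum of factors.

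Hence there is a subset $I_j\subset I$ such that the differentials of $Z'\to X_j$ and $Z'\to X_{I_j}$ have the same kernel at a general point. The image of $Z$ in $X_{I_j}\times X_j$ is then generically finite over both factors. Since $f_j$ is not virtually imprimitive, $I_j$ consists of a single index $i(j)$.

For $a\in I$, put $P_a=\{a\}\cup\{j\mid i(j)=a\}$ and let $Z_a$ be the image of $Z$ in $X_{P_a}$. It is generically finite over each of its factors. The variety $Z$ is contained in $\prod Z_a$ and both have dimension $\dim X_I$, so they are equal. Finally, normalize a model of $f_i$ in $\IC(Z_a)$. The branch divisor is invariant, hence empty by Proposition \ref{prop:model}.
\end{proof}

\begin{remark}
Proposition \ref{prop:min} excludes invariant families of subvarieties of intermediate dimension that cover $X$. We do not know whether a transformation that is not special can have a Zariski dense set of isolated periodic subvarieties of intermediate dimension. We have also not treated non-projective manifolds.
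\end{remark}

\begin{example}
A special transformation has a periodic divisor on $X$, lying over the singular locus of the quotient. So no loxodromic transformation is special when $X$ has Picard rank two. The same holds when $X$ is of one of O'Grady's types, or more generally when $\dim X\geq6$ and $X$ is not birational to $S^{[n]}$ or $K_n(A)$.

Non-special transformations also exist on Hilbert schemes. Let $S$ be a K3 surface with two distinct quartic polarizations $h_1,h_2$ and no lines (see \cite{Ogu}). Let $2\delta$ be the class of the exceptional divisor of $S^{[2]}$. Beauville's involution $\iota_i$ of $S^{[2]}$ fixes the ample class $h_i-\delta$ and acts by $-1$ on its orthogonal \cite{Bea,OG}. So $\iota_1\iota_2$ is loxodromic, and its periodic classes are orthogonal to $h_1-\delta$. It has no periodic divisor, so it is not special.
\end{example}

\begin{example}\label{ex:fujiki}
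The group $Q_8/\{\pm1\}\cong(\IZ/2)^2$ acts on $\IP^1$. It acts on the binary forms $u=xy$, $v=x^2+y^2$, $w=x^2-y^2$ through its three nontrivial characters. Consider a general surface
\[
S=\{\alpha\,u_1u_2u_3+\beta\,v_1v_2v_3+\gamma\,w_1w_2w_3=0\}\subset(\IP^1)^3.
\]
At each base point of this net the three products are local coordinates, so $S$ is a smooth K3 surface. The group $F=\{(a_1,a_2,a_3)\mid a_1a_2a_3=1\}\cong(\IZ/2)^4$ preserves the equation and acts symplectically on $S$.

The three projections $S\to\IP^1\times\IP^1$ are finite double covers, and their involutions commute with $F$. The product $g$ of these involutions acts on the span of the three hyperplane classes with eigenvalues $9\pm4\sqrt5$ and $-1$. If $C$ were a periodic curve, $C+g(C)$ would be orthogonal to this span. So $g$ has no periodic curve.

Stabilizers in $F$ have order at most two, so the eight fixed points of each involution form one orbit. It follows that the singularities of $S^2/(F\times\kS_2)$ are locally $(\IC^2/\pm1)\times\IC^2$ or $(\IC^2/\pm1)^2$. Blowing up the sixteen singular surfaces in turn gives Fujiki's IHS fourfold $X$ \cite{Fuj,Men}. On it, $g$ induces a loxodromic transformation of type (F).

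This transformation is of neither type (H) nor type (K). To see this, let $U$ be the complement of the periodic divisors. The group $\pi_1(U)$ is unchanged by iteration and by birational conjugacy between IHS manifolds. For a loxodromic automorphism of a K3 surface $S'$, only finitely many irreducible curves are orthogonal to $\theta_++\theta_-$. Restricting to general fibres, one sees that the periodic prime divisors of $S'\times S'$ are pulled back from periodic curves. So in our example $\pi_1(U)\cong(\IZ/2)^5$. In type (H) we have $\pi_1(U)\cong\Pi\wr\kS_2$, where $\Pi$ is the fundamental group of the complement of the periodic curves; this is either $\IZ/2$ or nonabelian. In type (K) the group $\pi_1(U)$ is infinite.
\end{example}

\end{document}
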